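# The K-theory of nuclear modules over Banach algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, in all degrees, the algebraic $K$-theory of the dualizable category of nuclear modules over a Banach algebra. It is the fibre of the Chern character from topological $K$-theory to cyclic homology. It follows that the $K$-theory of nuclear modules on a complex manifold is Deligne $K$-theory, which is the modified Hodge conjecture of Clausen and Scholze in its liquid form. The proof rests on a continuity theorem for infinitesimal $K$-theory and an automatic continuity theorem for Hochschild homology.

## 1. Introduction

Let a finite group $G$ act on a locally compact Hausdorff space $X$. Arnone, Mukherjee and Nikolaus evaluate an algebraic and an analytic invariant of this action, and find Bredon sheaf cohomology both times.

**Theorem** ([AMN, §9]). *For a dualizable category $\mathcal C$ one has*
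$$K(\mathrm{Shv}_G(X,\mathcal C))\simeq\Gamma^G_{\mathrm{Br},c}(X,K_G\mathcal C),\qquad K^{\rm top}(G\ltimes C_0(X))\simeq\Gamma^G_{\mathrm{Br},c}(X,K_G^{\rm top}).$$

They view these formulas as an instance of an analogy between Efimov's $K$-theory of dualizable categories [E1] and topological $K$-theory. One would like a comparison theorem behind the analogy: a dualizable category attached to each Banach algebra, whose algebraic $K$-theory recovers topological $K$-theory. Modules over the underlying ring do not achieve this, since $K_{-2}(\mathbb C)=0$. We show that nuclear modules do, up to an explicit error term.

**Theorem A** (Theorem 7.1). *For every unital real or complex Banach algebra $A$ there is a natural fibre sequence*
$$K(\mathrm{Nuc}(A))\longrightarrow K^{\rm top}(A)\xrightarrow{\ \rm ch\ }\Sigma^2HC^r(A).$$
*In particular, the first map is an isomorphism in degrees $\le0$, and an equivalence with finite coefficients.*

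### Nuclear Modules

A countable family in a Banach space is *rapid* if its norms are $p$-summable for all $p>0$. The cyclic homology $HC^r(A)$ is formed with rapid sums of elementary tensors.

**Definition.** Let $S(A)$ be the ring of $\mathbb N\times\mathbb N$ matrices over $A$ whose entries form a rapid family. Then $\mathrm{Nuc}(A)$ is the category of complexes $N$ of modules over the unitalization of $S(A)$ such that $S(A)\otimes^LN\to N$ is an equivalence.

For algebras of holomorphic functions, Proposition 2.5 identifies this with the category of liquid modules generated by colimits of Hilbert spaces along operators with rapid singular values. Clausen and Scholze also have a gaseous theory, with faster decay, which is not treated here.

### Complex Manifolds and Hodge Classes

For a complex manifold $M$, the $K$-theory of nuclear modules forms a sheaf of spectra on $M$, with global sections $K^{\rm an}(M)$. The *modified Hodge conjecture*, presented by Clausen [Cl] as part of joint work with Scholze, predicts the following description.

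**Theorem B** (Theorem 7.3). *For every complex manifold $M$ there is a natural fibre sequence*
$$K^{\rm an}(M)\longrightarrow KU^M\xrightarrow{\ \rm ch\ }\bigoplus_{i\ge1}R\Gamma(M,\Omega^{<i})[2i].$$
*If $M$ is compact Kähler, the Chern characters of classes in $K_0^{\rm an}(M)$ span exactly the rational Hodge classes.*

The classical Hodge conjecture asks the same of perfect complexes on a projective manifold, and does not follow.

### Continuity Theorems

Theorem A combines two independent results. Write $K^{\inf}$ for the fibre of the Chern character $K\to HC^-$.

**Theorem C** (Theorem 4.4). *The functors $K^{\inf}(S(-))$ and $HP(S(-))$ are invariant under Lipschitz homotopies of Banach algebras.*

**Theorem D** (Theorem 6.4). *For unital $A$, the Hochschild and cyclic homology of the abstract $\mathbb Q$-algebra $S(A)$ are $HH^r(A)$ and $HC^r(A)$.*

The closest earlier result is due to Cortiñas and Thom [CT1], following Higson [H], Suslin–Wodzicki [SW], Wodzicki [W2] and Cuntz–Thom [CuT]. They prove a sequence like that of Theorem A after stabilizing by an operator ideal, with the algebraic cyclic homology of the stabilized ring as error term. We borrow their use of $K^{\inf}$. Their method needs a root of the ideal to contain $\mathrm{diag}(1,\frac12,\frac13,\dots)$, which fails for rapid decay. Wodzicki's address [W2] announces further computations for operator ideals, and we claim no priority for the case $A=\mathbb C$.

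Our route to Theorem C is to observe that bounded operators modulo rapid ones form an *adically complete* ring, and to prove a continuity theorem for such rings. This was suggested by Efimov's theorem on nuclear modules over adic rings [E2]. The adic counterpart of Theorem D is due to Córdova Fedeli [CF].

Rosenberg conjectured that the algebraic $K$-theory of a $C^*$-algebra is homotopy invariant in negative degrees, and agrees with topological $K$-theory in positive degrees with finite coefficients; see [R, CT2, Ao]. Theorem A proves the analogous statements for nuclear modules over all Banach algebras. It makes no assertion about the underlying rings.

## 2. Preliminaries

Rings are $\mathbb Q$-algebras and need not be unital. Banach spaces are regarded as real unless stated otherwise. Functors on Banach algebras are extended to filtered systems by taking colimits.

### 2.1. Invariants of rings

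Put $R^+=\mathbb Q\oplus R$, and $E(R)=\mathrm{fib}(E(R^+)\to E(\mathbb Q))$ for a localizing invariant $E$. The functor $K$ is nonconnective. Hochschild and cyclic theories without a superscript are taken over $\mathbb Q$ and ignore topologies. There are fibre sequences
$$K^{\inf}\to K\to HC^-,\qquad \Sigma HC\to HC^-\to HP.\tag{2.1}$$
We use the following known results.

**Theorem 2.2.**

1. ([C1, CQ, G1, G2]; see [LT, §3].) *Let $E$ be $K^{\inf}$ or $HP$. Then $E$ sends extensions of rings to fibre sequences and vanishes on nilpotent rings. Moreover $E(R)\simeq E(\pi_0R)$ for every connective $\mathbb Q$-algebra spectrum $R$.*
2. ([G2].) *For a nilpotent ideal $N$ in a unital ring $R$, there is a natural isomorphism $K_q(R,N)\cong HC_{q-1}(R,N)$.*
3. ([Ca, KW].) *$K$ commutes with arbitrary products of additive categories.*

The groups $K^{\inf}_q$, $HP_q$, and $K_q$ for $q\le0$, are split exact and matrix stable. This gives two rules [C2, §2.2].

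* **(R1)** A sum of homomorphisms with orthogonal images induces the sum of the induced maps.
* **(R2)** If $R$ is an ideal of a unital ring in which $vu=1$, then $x\mapsto uxv$ induces the identity on the invariants of $R$.

Both rules also hold for $K^{\rm top}$. By Wodzicki's excision theorem [W1], they hold for $HH$ on H-unital rings.

### 2.2. Rapid decay

For a countable set $Z$ and a Banach space $W$, put $s(Z,W)=\bigcap_{p>0}\ell^p(Z,W)$ and $s(Z)=s(Z,\mathbb R)$. Summation over fibres makes $s$ covariant in $Z$. Rapid families are closed under external products and under $\lambda\mapsto|\lambda|^t$ for $t>0$. Each is dominated by a strictly positive one. In decreasing order, the latter is $O(k^{-m})$ for all $m$.

Let $W_0\otimes^r\dots\otimes^rW_n$ be the subspace of the completed projective tensor product consisting of the sums $\sum_k\lambda_kx^0_k\otimes\dots\otimes x_k^n$ with $\lambda$ rapid and the $x^i_k$ bounded. Using these tensor powers in the Hochschild complex gives a complex $C^r(A)$ with homology $HH^r(A)$. Using them in Connes' complex gives $HC^r(A)$.

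For unital complex $A$ one may equally take tensor products over $\mathbb C$. Indeed, the usual homotopy inserting the separability idempotent of $\mathbb C/\mathbb R$ [L, 1.2.13] is bounded and preserves rapid sums.

A *weight* is an element $\lambda\in s(\mathbb N)$ with $0<\lambda_i\le1$. Let $d_\lambda$ be the corresponding diagonal matrix. Let $S_\lambda(A)\subset S(A)$ be the Banach algebra with norm $\sum_{i,j}\|x_{ij}\|/\lambda_i\lambda_j$.

**Lemma 2.3.** *The ring $S=S(A)$ is the filtered union of the $S_\lambda(A)$. If $A$ is unital, then $S$ is the filtered union of the free modules $d_\lambda S^+$, and also of the $S^+d_\lambda$. In that case $S\otimes^L_{S^+}S\simeq S$, so $S$ is H-unital.*

*Proof.* Given finitely many elements of $S$, let $\mu_i$ be the largest norm occurring in their $i$-th rows and columns. Choose a weight $\lambda\ge c\mu^{1/4}$ with $c>0$. Then $\|x_{ij}\|/\lambda_i\lambda_j\le c^{-2}\|x_{ij}\|^{1/2}$, so the given elements lie in $S_\lambda(A)\cap d_\lambda Sd_\lambda$. For unital $A$, multiplication by $d_\lambda\in S$ on either side of $S^+$ is injective. Hence $S$ is flat and $S^2=S$. ∎

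### 2.3. Nuclear modules

Let $A$ be a unital Banach algebra, or a filtered system of such. By Lemma 2.3, the functor $D(S^+)\to D(\mathbb Q)$ is a localization with kernel $\mathrm{Nuc}(A)$. The inclusion of the kernel has the colimit-preserving right adjoint $S\otimes^L_{S^+}-$. Thus $\mathrm{Nuc}(A)$ is dualizable, and every localizing invariant satisfies
$$E(\mathrm{Nuc}(A))\simeq E(S(A)).\tag{2.4}$$

The next proposition only serves to match our definition with the liquid one. It uses that dual nuclear Fréchet spaces are flat as liquid vector spaces, and that their liquid tensor product is the usual completed one [CS2, Lecture VIII]. Let $\mathcal N$ be the localizing subcategory of the derived category of liquid $\mathbb C$-vector spaces generated by sequential colimits of separable Hilbert spaces along operators with rapid singular values.

**Proposition 2.5.** *Let $A=\mathcal O(Y)$ be the algebra of germs along a compact subset $Y$ of a complex manifold. Then $\mathrm{Nuc}(A)\simeq\mathrm{Mod}_A(\mathcal N)$.*

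*Proof.* Restriction of Bergman spaces to a relatively compact open subset is a composite of arbitrarily many Hilbert–Schmidt operators. Hence $A\in\mathcal N$.

Put $\sigma=\operatorname{colim}_\lambda\ell^1(\mathbb N,1/\lambda)$. This is a filtered colimit of generators of $\mathcal N$. Every operator with rapid singular values factors through $\sigma$, so $\sigma$ generates $\mathcal N$. By the quoted facts, $R\Gamma(*,\sigma\otimes A\otimes\sigma)=S(A)$.

The functors $\Psi(N)=(A\otimes\sigma)\otimes^L_{S^+}N$ and $\Phi(V)=R\Gamma(*,\sigma\otimes V)$ preserve colimits, and $\Phi\Psi(N)\simeq S\otimes_{S^+}^LN\simeq N$. Multiplying rows by columns gives a map $\Psi\Phi\to\mathrm{id}$. It is an equivalence on the generator $A\otimes\sigma$, hence everywhere. ∎

## 3. Generalities on operator ideals

Fix a unital Banach algebra $A$. Let $B=B(A)$ be the algebra of bounded $A$-linear endomorphisms of $\ell^1(\mathbb N,A)$. Its elements are the matrices with $\sup_j\sum_i\|x_{ij}\|<\infty$. Infinite block sums give an Eilenberg swindle, so localizing invariants vanish on $B$. We freely replace $\mathbb N$ by other countably infinite sets.

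Put $d=\mathrm{diag}(1,\frac12,\frac13,\dots)$ and
$$I_n=\{ad^nb:a,b\in B\},\qquad I=I_1,\qquad J=\bigcap_nI_n.$$
A scalar diagonal matrix lies in $I_n$ whenever its entries are $O(i^{-n})$ in some enumeration. Applying this to $d^n\oplus d^n$ shows that $I_n$ is closed under addition, and so is an ideal.

**Lemma 3.1.**

1. $I_mI_n\subset I_{m+n}$.
2. *The map $B/J\to\lim_nB/I_n$ is bijective.*
3. $J^2\subset BSB\subset J$.

*Proof.* (1) Write $y\in B$ as $y'+y''$, where $y'$ retains the entries with $i\ge j$. Then
$$d^myd^n=(d^my'd^{-m})\,d^{m+n}+d^{m+n}\,(d^{-n}y''d^n).$$
Both bracketed matrices are dominated entrywise by $y$, so they belong to $B$.

(2) Given $x_k=a_kd^kb_k$ for $k\ge2$, we must sum the $x_k$ adically. Let $x_k'$ be obtained by setting the first $N_k$ entries of $d^k$ equal to zero. Then $x_k'\equiv x_k$ modulo $J$. For $N_k$ large, rescaling gives $x_k'=a_k'\delta_kb_k'$, where $\|a'_k\|\le1$, $\|b_k'\|\le2^{-k}$, and $\delta_k$ is diagonal with $j$-th entry at most $2^{-k^2}j^{1-k}$.

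The series $\sum_{k>n}x_k'$ converges in norm and factors through $\bigoplus_{k>n}\delta_k$. The $(k,j)$-entry of this diagonal matrix is at most $(2^kj)^{-n}$. Enumerating by $2^{k-1}(2j-1)$ shows that the series lies in $I_n$. Therefore $\sum_kx_k'$ is the required sum.

(3) The second inclusion holds because $d_\lambda\in J$. For the first, take $x\in J$ and write $x=a_nd^nb_n$ for every $n$. Let $p_k$ project onto the first $2^k$ coordinates. Choose $n(k)\to\infty$ so slowly that $\|a_{n(k)}\|\|b_{n(k)}\|=O(2^k)$, and put $x_k=a_{n(k)}d^{n(k)}p_kb_{n(k)}$. Then $\|x-x_k\|=O(2^{-mk})$ for every $m$. Choose $y_k$ likewise for $y\in J$, and set $x_0=y_0=0$. Telescoping gives
$$xy=\sum_{k\ge0}\Big((x_{k+1}-x_k)(y-y_k)+(x-x_{k+1})(y_{k+1}-y_k)\Big).$$
This is a sum of four series $\sum_ku_kp_{k+1}v_k$ in which $\varepsilon_k=\|u_k\|\|v_k\|$ is $O(2^{-mk})$ for every $m$. Each factors, as in (2), through the diagonal matrix with entry $2^k\varepsilon_k$ repeated $2^{k+1}$ times. That matrix belongs to $S$. ∎

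**Proposition 3.2.** *Base change along $S^+\to B$ gives a Verdier sequence of dualizable categories*
$$\mathrm{Nuc}(A)\to D(B)\to D(B'),$$
*where $B'$ is connective and $\pi_0B'=B/BSB$.*

*Proof.* The right adjoint of the first functor is $S\otimes^L_{S^+}-$, which preserves colimits. Lemma 2.3 gives
$$S\otimes^L_{S^+}B\otimes^L_{S^+}S=\bigcup_{\lambda,\mu}d_\lambda Bd_\mu=S.$$
So the unit of the adjunction is an equivalence. The quotient is compactly generated by the image of $B$. The endomorphism ring of this generator is the cofibre $B'$ of $B\otimes^L_{S^+}S\otimes^L_{S^+}B\to B$. ∎

## 4. Continuity and homotopy invariance

In this section $E$ denotes $K^{\inf}$ or $HP$. A unital ring is *properly infinite* if it has elements with $vu=v'u'=1$ and $vu'=v'u=0$.

**Lemma 4.1.** *If the rings $R_n$ are properly infinite, then $E(\prod R_n)\simeq\prod E(R_n)$.*

*Proof.* Every finitely generated projective $R_n$-module is a summand of $R_n$. Hence $\mathrm{Proj}(\prod R_n)\simeq\prod\mathrm{Proj}(R_n)$, and $K$ preserves the product by Theorem 2.2(3).

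The same applies to the rings of dual numbers $R_n[\epsilon]$. The group $HH_q(R)$ is a natural summand of $HC_q(R[\epsilon],\epsilon)$, namely the part of weight one in $\epsilon$. By Theorem 2.2(2), $HH$ preserves the product too (compare [CF]).

Homotopy fixed points for the circle commute with products, and homotopy orbits commute with products of connective spectra. So $HC^-$ and $HC$ preserve the product. Now apply (2.1). ∎

**Theorem 4.2.** *Let $R$ be properly infinite. Let $N_1\supset N_2\supset\cdots$ be ideals such that each $N_1/N_n$ is nilpotent and $R\cong\lim R/N_n$. Then $E(N_1)=0$.*

*Proof.* Put $P=\prod_nN_n$. Excision, and Lemma 4.1 applied to $\prod R$ and $\prod R/N_n$, give
$$E(P)\simeq\prod_nE(N_n)\simeq\prod_nE(N_1).$$
Thus each $x\in E_q(N_1)$ determines a class $\xi=(x,x,\dots)\in E_q(P)$. This class is fixed by the shift $\sigma(x_1,x_2,\dots)=(x_2,x_3,\dots)$.

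Completeness provides a ring homomorphism
$$\phi:P\to N_1,\qquad\phi(x_1,x_2,\dots)=\sum_nu^{n-1}u'x_nv'v^{n-1}.$$
It is the orthogonal sum of $u'\,\mathrm{pr}_1\,v'$ and $u\,(\phi\sigma)\,v$. By (R1) and (R2), $\phi_*\xi=x+\phi_*\xi$. Hence $x=0$. ∎

**Corollary 4.3.** *For unital $A$, the inclusion $S(A)\subset I(A)$ induces an equivalence on $E$, and an isomorphism on $K_q$ for $q<0$.*

*Proof.* Consider the maps $B'\to B/BSB\to B/J\to B/I$. The first two are $E$-equivalences by Theorem 2.2(1) and Lemma 3.1(3). The third is one by Theorem 4.2 and Lemma 3.1(1),(2). Proposition 3.2 now gives the first assertion.

By (2.1), the fibre of $K(B')\to K(B/I)$ is then the suspension of the fibre of $HC(B')\to HC(B/I)$. The latter fibre is connective. So for $q<0$ we obtain $K_q(S)\cong K_{q+1}(B')\cong K_{q+1}(B/I)\cong K_q(I)$. ∎

With this corollary available, a dyadic form of the argument of Kasparov, Higson [H] and Cuntz–Thom [CuT] applies.

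**Theorem 4.4.** *Let $\varphi_t:A'\to A$, $t\in[0,1]$, be homomorphisms of Banach algebras, Lipschitz in $t$ for the operator norm. Then $\varphi_0$ and $\varphi_1$ induce the same map $E_*(S(A'))\to E_*(S(A))$.*

*Proof.* Adjoining units, we may assume that everything is unital. By Corollary 4.3 it suffices to compare the two maps in $E_*(I)$.

Suppose that $\alpha,\beta:S(A')\to B$ are homomorphisms which agree modulo $I$. They induce a map
$$[\alpha,\beta]:E_*(S(A'))\to E_*(B\times_{B/I}B)\cong E_*(I).$$
These maps obey the usual rules for quasi-homomorphisms [CuT, §3]. They are additive for block sums and invariant under reindexing. They satisfy $[\alpha,\beta]+[\beta,\gamma]=[\alpha,\gamma]$. If $\alpha$ and $\beta$ take values in $I$, then $[\alpha,\beta]=\alpha_*-\beta_*$.

Let $Q$ range over the dyadic subintervals of $[0,1]$. Write $l(Q)$, $m(Q)$, $r(Q)$ for the left endpoint, midpoint and right endpoint. For $f\in\{l,m,r\}$ put $\alpha_f=\bigoplus_Q\varphi_{f(Q)}$.

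On $d_\lambda S(A')$, the difference of any two of these homomorphisms factors through the diagonal matrix with entries $|Q|\lambda_i$. At most $2\varepsilon^{-1}\sum\lambda_i$ of those entries are $\ge\varepsilon$. Hence this matrix lies in $I$.

Every $Q\neq[0,1]$ is the left or right half of a unique dyadic interval. Therefore
$$[\alpha_l,\alpha_r]=\varphi_{0*}-\varphi_{1*}+[\alpha_l,\alpha_m]+[\alpha_m,\alpha_r]=\varphi_{0*}-\varphi_{1*}+[\alpha_l,\alpha_r].\qquad∎$$

## 5. Comparison with topological K-theory

Let $M(A)=\ell^1(\mathbb N\times\mathbb N,A)$. Finite matrices are dense in $M(A)$ and in each $S_\lambda(A)$. So the corner embeddings of $A$ into these algebras are $K^{\rm top}$-equivalences. The usual comparison map for Banach algebras [R] therefore yields
$$c:K(S(A))\to K^{\rm top}(M(A))\simeq K^{\rm top}(A).$$
By Lemma 2.3, $c$ is an isomorphism on $\pi_0$.

For unital $A$ we have $M(A)\subset I$, as one sees by factoring out the diagonal matrix of column norms. The corner embedding of $A$ into the norm closure $\overline I$ is also a $K^{\rm top}$-equivalence. Indeed, $\overline I$ is the closure of $\bigcup_kp_kB$, and $p_kB$ is a square-zero extension of a matrix algebra over $A$.

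**Theorem 5.1.** *For every Banach algebra $A$, the fibre of $c$ is naturally equivalent to $\Sigma HC(S(A))$.*

*Proof.* **Step 1: forcing homotopy invariance.** Let $U$ range over the bounded, convex, conjugation-invariant open neighbourhoods of $\Delta^n$ in its complex affine span. Let $A\langle\Delta^n\rangle$ be the system of algebras of bounded holomorphic maps $U\to A\otimes_{\mathbb R}\mathbb C$ commuting with conjugation. For an invariant $F$ of rings put
$$F^h(A)=|F(S(A\langle\Delta^\bullet\rangle))|.$$

By the Cauchy estimates, restriction to $U'\Subset U$ is Lipschitz homotopic to evaluation at a vertex. Theorem 4.4 thus gives $F(S(A))\simeq F^h(A)$ for $F=K^{\inf}$ and $F=HP$.

On the other hand, $HC^h=0$. Each term of Connes' complex is a summand of a tensor power of $S(A\langle\Delta^\bullet\rangle)$. Such a tensor power is a module over the contractible simplicial ring $\mathbb Q[\Delta^\bullet]$ of polynomial functions, and so is contractible.

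Now (2.1) gives fibre sequences
$$\Sigma HC(S(A))\to K(S(A))\to K^h(A),\qquad K^{\inf}(S(A))\to K^h(A)\to HP(S(A)).\tag{5.2}$$
The first shows that $K_q^h(A)=K_q(S(A))$ for $q\le0$. The functor $S$ is exact by the open mapping theorem. So the second shows that $K^h$ is excisive, and that it inverts $A\to A\langle\Delta^1\rangle$.

As $K^{\rm top}$ is homotopy invariant, $c$ factors through $K^h$. It remains to prove that $c_q:K^h_q\to K_q^{\rm top}$ is bijective. We know this for $q=0$.

**Step 2: positive degrees.** Let $PA\subset A\langle\Delta^1\rangle$ consist of the functions vanishing at $0$, and let $\Omega A\subset PA$ consist of those vanishing also at $1$. Both theories vanish on $PA$. Hence $c_{q+1}(A)$ is identified with $c_q(\Omega A)$, and induction settles all $q\ge0$.

**Step 3: negative degrees.** Let $q<0$, and assume that $c_{q+1}$ is always bijective. We may take $A$ unital.

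Let $W(A)$ be the Banach algebra of Laurent series with $\sum(1+|k|)\|f_k\|<\infty$. Let $T(A)=M(A)\oplus W(A)$ be the algebra of Toeplitz matrices with such symbols, perturbed by $M(A)$. Its multiplication is bounded: the product of the Toeplitz matrices of $z^k$ and $z^l$ differs from that of $z^{k+l}$ in at most $|k|$ entries. We obtain an extension
$$0\to M(A)\to T(A)\to W(A)\to0.$$

Let $j:A\to M(A)$ be the corner embedding. The unital map $A\to T(A)$ is the orthogonal sum of $j$ and of its own conjugate by the shift. So the composite of $j$ with $M(A)\to T(A)$ is zero on $K_q^h$ and on $K_q^{\rm top}$. In particular, the boundary map $K_{q+1}^{\rm top}(W(A))\to K_q^{\rm top}(M(A))$ is onto. Since $c_{q+1}(W(A))$ is onto, so is $c_q(M(A))$.

Reindexing gives a homomorphism $S(M(A))\subset M(M(A))\cong M(A)\subset I$. By Corollary 4.3 and (R2), it induces a retraction
$$\rho:K_q^h(M(A))\to K_q^h(A)$$
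of $j_*$. Passing to $K^{\rm top}(\overline I)$ identifies $c_q(A)\rho$ with $c_q(M(A))$. Thus $c_q(A)$ is onto.

Finally, suppose that $c_q(x)=0$. Write $j_*x=\partial\xi$ with $\xi\in K^h_{q+1}(W(A))$. The class $c_{q+1}(\xi)$ lifts to $K^{\rm top}_{q+1}(T(A))$. By the induction hypothesis, $\xi$ lifts to $K^h_{q+1}(T(A))$. Hence $x=\rho\,\partial\xi=0$. ∎

## 6. Hochschild homology of nuclear modules

A rapid sum of Hochschild chains can be encoded as a single chain of block diagonal matrices. To prove Theorem D we must make this encoding homotopy coherent.

### 6.1. Rapid sums

Let $\mathrm{Set}$ be the category of countable sets, and $\mathrm{Inj}$ its subcategory of injections. For a presheaf $F$ of abelian groups on $\mathrm{Set}$, or a complex of such, define
$$L(F)=F\otimes^L_{\mathrm{Set}}s,\qquad L'(F)=F\otimes^L_{\mathrm{Inj}}s$$
by two-sided bar constructions. Write $\mathbb Z[Y]$ for the free presheaf represented by $Y$. Then $L(\mathbb Z[Y])\simeq s(Y)$.

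**Lemma 6.1.** *The natural map $L'(F)\to L(F)$ is an equivalence.*

*Proof.* Resolving $F$, we may assume that $F=\mathbb Z[Y]$. Let $\mathcal C$ be the category of countable sets over $Y$ and injections. Denote fibre products over $Y$ by juxtaposition. For $T\in\mathcal C$ put
$$X(T)=\operatorname{hocolim}_{Z\in\mathcal C}s(TZ).$$
Summation gives a map $X(T)\to s(T)$, split by the object $Z=Y$. We show that it is an equivalence. The case $T=Y$ is the lemma.

We first claim that the object $Z'=Y$ gives a surjection
$$H_qX(T)\to\operatorname{colim}_{Z'\in\mathcal C}H_qX(TZ').\tag{$*$}$$
A cycle $c$ in $X(TZ')$ consists of finitely many rapid functions. Dominate them by a positive rapid function of the $Z'$-coordinate, and enumerate $Z'$ in decreasing order of that function. This embeds $Z'$ in $Y\times\mathbb N_0$.

Now $c$ is a sequence of cycles $c_k$ in $X(T)$ with $\sum_kk\|c_k\|_p^p<\infty$ for all $p>0$. Therefore $c'_k=\sum_{j>k}c_j$ defines a cycle in $X(T\times\mathbb N_0)$, and
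$$c-\Big(\sum_kc_k\Big)\delta_0=\mathrm{shift}(c')-c'.$$
The shift is a morphism of $\mathcal C$, so $(*)$ is onto. The same calculation, for a single function in $s(TZ')$, gives $H_0X(T)=s(T)$.

Let $q\ge1$, and suppose that $H_jX(T)=0$ for $0<j<q$ and all $T$. Put
$$X_2=\operatorname{hocolim}_{Z,Z'}s(TZZ').$$
We use the following maps.

* The maps $\iota_1,\iota_2:X(T)\to X_2$ set $Z'=Y$, respectively $Z=Y$.
* The maps $\pi_1,\pi_2:X_2\to X(T)$ sum over $Z'$, respectively $Z$.
* The map $\Delta:X(T)\to X_2$ is induced by the diagonals $Z\to ZZ$.
* The map $\mu:X_2\to X(T)$ is induced by $(Z,Z')\mapsto ZZ'$.

The composites $\pi_i\iota_i$, $\pi_i\Delta$ and $\mu\iota_i$ are the identity. So is $\mu\Delta$ on homology, because $Z\to ZZ$ is a natural injection. The composite $\pi_1\iota_2$ factors through $s(T)$, so it vanishes on $H_q$.

Consider the spectral sequence for $X_2=\operatorname{hocolim}_{Z'}X(TZ')$. By the induction hypothesis and $(*)$, the kernel of $\pi_2$ on $H_qX_2$ is the image of $\iota_1$. So for $x\in H_qX(T)$ we have $\Delta x=\iota_1y+\iota_2x$ for some $y$. Applying $\pi_1$ gives $y=x$. Applying $\mu$ gives $x=2x$, so $x=0$. ∎

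### 6.2. Automatic linearity

Let $N$ be countable. A *family of maps* $(g_k)_{k\in N}:F\to F'$ means a map $g:\mathbb Z[N]\otimes F\to F'$. Together with $\lambda\in s(N)$, it induces a map $L(F)\to L(F')$. On bar constructions, this uses the functor $Z\mapsto N\times Z$, the map $F(Z)\to F'(N\times Z)$ given by $g$, and $\lambda\otimes-:s(Z)\to s(N\times Z)$.

Write $\sum_k\lambda_k[g_k]$ for the effect on homology. This expression is additive in $g$ and linear in $\lambda$. It is also compatible with reindexing along any map $h:N'\to N$, by means of the natural transformation $h\times\mathrm{id}$.

For a Banach space $V$, let $\ell(V)$ be the presheaf $Z\mapsto\ell^\infty(Z,V)$. Part (1) below adapts the doubling argument of [CS1, Lecture IV].

**Lemma 6.2.** *Let $F$ be a torsion-free presheaf.*

1. *The map $L(F)\to L(F\otimes\ell(\mathbb R))$ is an equivalence.*
2. *For a bounded family of linear maps $g_k:V\to V'$, one has $\sum\lambda_k[g_k]=[\sum\lambda_kg_k]$ on $H_*L(F\otimes\ell(V))$.*

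*Proof.* (1) The $\mathbb Q$-linear dual of $L(F)$ is $R\mathrm{Hom}(F,s^*)$, and $s^*$ is a sheaf for finite disjoint unions. Both sheafification and the inclusion of sheaves are exact for this topology. Hence $L(F)$ depends only on the sheafification of $F$.

The constant presheaf $\mathbb Z$ sheafifies to the bounded integer-valued functions. The quotient of $\ell(\mathbb R)$ by these is $\mathrm{Map}(-,\mathbb R/\mathbb Z)$. So it suffices to show that $L(F\otimes\mathrm{Map}(-,\mathbb R/\mathbb Z))=0$. Multiplication by $2^k$ is a family of endomorphisms of this presheaf. The operator $P=\sum_{k\ge0}2^{-k}[2^k]$ satisfies $P=\mathrm{id}+P$, which proves the claim.

(2) We first show that
$$\sum\lambda_k[c_kg_k]=\sum\lambda_kc_k[g_k]\tag{$**$}$$
for bounded real $c_k$. For integers, partition $N$ according to the value of $c_k$. We may therefore assume that $0\le c_k<1$.

Let $c_{kj}$ be the fractional part of $2^jc_k$, for $j\ge0$. Then $2c_{kj}=c_{k,j+1}+\epsilon_{kj}$ with $\epsilon_{kj}\in\{0,1\}$. Put $P=\sum_{k,j}\lambda_k2^{-j}[c_{kj}g_k]$. We find
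$$P=\sum_{k,j}\lambda_k2^{-j-1}\big([c_{k,j+1}g_k]+\epsilon_{kj}[g_k]\big)=P-\sum_k\lambda_k[c_kg_k]+\sum_k\lambda_kc_k[g_k].$$
This proves $(**)$.

Now enumerate $N$ so that $|\lambda|$ is dominated by a positive, decreasing, rapid sequence $\nu$. The tails $\mu_k=\sum_{j\ge k}\nu_j$ are rapid, and the operators $h_k=\mu_k^{-1}\sum_{j\ge k}\lambda_jg_j$ are uniformly bounded. We have $h_k=(\lambda_k/\mu_k)g_k+(\mu_{k+1}/\mu_k)h_{k+1}$. So $(**)$ gives
$$\sum\mu_k[h_k]=\sum\lambda_k[g_k]+\sum\mu_{k+1}[h_{k+1}].$$
Hence $\sum\lambda_k[g_k]=\mu_1[h_1]=[\sum\lambda_kg_k]$. ∎

For a rapid sequence $w$ in a Banach space $W$, let $W_w$ be the image of $\ell^2\to W$, $c\mapsto\sum c_kw_k$, with the quotient Hilbert norm. These subspaces form a filtered system. Put $\underline W=\bigcup_w\ell(W_w)$. Then $\underline W(*)=W$. If $W$ is a Banach algebra, then $\underline W$ is a presheaf of rings.

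**Proposition 6.3.** *Summation is an equivalence*
$$L(\underline W_0\otimes\dots\otimes\underline W_n)\simeq W_0\otimes^r\dots\otimes^rW_n.$$

*Proof.* Write $w_k=\lambda_kw'_k$ with $\lambda$ and $w'$ rapid. Let $\phi_k:W_w\to\mathbb R$ be the $k$-th coordinate of the preimage of least norm. The inclusion $W_w\to W_{w'}$ equals $\sum_k\lambda_k\phi_k(-)w_k'$.

Apply Lemma 6.2(2) in each tensor factor. It shows that the transition from level $w$ to level $w'$ factors, on homology, through
$$L\big(\mathbb Z[\mathbb N^{n+1}]\otimes\ell(\mathbb R)^{\otimes(n+1)}\big)\simeq s(\mathbb N^{n+1}).$$
The last equivalence is Lemma 6.2(1). Thus all positive homology dies in the colimit.

In degree zero, the map to $s(\mathbb N^{n+1})$ evaluates the functionals $\bigotimes_i\lambda_{k_i}\phi_{k_i}$ on the summed tensor. Functionals restricted from $W$ are norm dense in the dual of the Hilbert space $W_w$. So all these values vanish if the sum is zero in $W_0\otimes^r\dots\otimes^rW_n$. This gives injectivity.

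For surjectivity, take a rapid sum with nonnegative coefficients $\nu_k^{n+2}$. Absorb one factor $\nu_k$ into each tensor factor. The resulting families are sections of the $\underline W_i$. ∎

### 6.3. The trace

Write $C(R)$ for the Hochschild complex $(R^{\otimes(\bullet+1)},b)$. For H-unital $R$ it computes $HH(R)$.

**Theorem 6.4.** *For a unital Banach algebra $A$, the trace*
$$\tau:C(S(A))\to C^r(A),\qquad x^0\otimes\dots\otimes x^n\mapsto\sum x^0_{i_0i_1}\otimes x^1_{i_1i_2}\otimes\dots\otimes x^n_{i_ni_0},$$
*is a quasi-isomorphism. It induces an equivalence $HC(S(A))\simeq HC^r(A)$.*

*Proof.* **Step 1: block sums.** Let $R$ be either $A$ or the filtered system $(S_\lambda(A))_\lambda$. Put $\widetilde R=A$ in the first case, and adjoin a unit in the second. For a countable set $Z$, consider the matrix rings
$$S_Z=s(Z\times Z,R)\ \subset\ D_Z=S_Z+\ell^\infty(Z,\widetilde R),$$
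where bounded functions are viewed as diagonal matrices. The estimate in Lemma 2.3 identifies $S_Z$, in the second case, with the rapid matrices over $A$ indexed by $Z\times\mathbb N$. So in both cases $S_Z$ is an H-unital ideal of $D_Z$.

Let $H(Z)$ be the Hochschild complex of $D_Z$ with coefficients in $S_Z$, relative to the subring of diagonal matrices with finitely many rational values. That subring is a filtered union of separable algebras, so working relative to it does not change homology [L, 1.2.13]. By H-unitality, $C(S_Z)\to H(Z)$ is then a quasi-isomorphism [W1, GG].

Extension by zero makes $H$ a functor on $\mathrm{Inj}$. By (R2), it sends injections of infinite sets to quasi-isomorphisms. Since $\mathrm{Inj}$ has an initial object,
$$\operatorname{hocolim}_{Z\in\mathrm{Inj}}H(Z\sqcup\mathbb N)\simeq C(S(R)).$$

Viewing families as diagonal matrices, define
$$C(\underline R(Z))\otimes s(Z)\to H(Z),\qquad(x^0\otimes\dots\otimes x^n)\otimes\lambda\mapsto\lambda x^0\otimes x^1\otimes\dots\otimes x^n.$$
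These maps are dinatural for injections, because the indicator function of a subset passes through the relative tensor signs. With Lemma 6.1 and Proposition 6.3, they give
$$\Theta_R:\ C^r(R)\simeq L'C(\underline R)\longrightarrow C(S(R)).$$
Taking $Z=*$ shows that the composite of $\Theta_R$ with $C(R)\to C^r(R)$ is induced by a corner embedding.

**Step 2: surjectivity.** Take $R=A$. The formula for $\tau$ defines compatible maps $H(Z)\to C^r(A)$. The sums are rapid, since the first matrix is rapid and each of the others is rapid plus diagonal. The trace of a block sum is the sum of its blocks. Hence $\tau\Theta_A$ is the identity on homology.

**Step 3: injectivity.** Take $R=(S_\lambda(A))_\lambda$. The corner embedding now comes from an injection of infinite index sets, so it is a quasi-isomorphism on $C$. By Step 1, $C(S(A))\to C^r(R)$ is injective on homology. It remains to show that the trace $C^r(R)\to C^r(A)$ is a homotopy equivalence.

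The space $C^r_n(R)$ is the subspace of $\ell^1(\mathbb N^{2n+2},A^{\widehat\otimes(n+1)})$ consisting of rapid sums of tensors $a_0e_{i_0j_0}\otimes\dots\otimes a_ne_{i_nj_n}$. One inclusion follows by expanding in matrix units. For the other, given such a sum with coefficients $0\le\nu_k\le1$, choose a weight with $\lambda_i\ge\nu_k^{1/(4n+4)}$ whenever $i$ occurs in the $k$-th term.

The Morita homotopy of [L, 1.2.4] is an alternating sum of maps $h_l$. The map $h_l$ sends the tensor above to
$$\delta_{j_0i_1}\cdots\delta_{j_{l-1}i_l}\;a_0e_{i_01}\otimes a_1e_{11}\otimes\dots\otimes a_le_{11}\otimes e_{1j_l}\otimes a_{l+1}e_{i_{l+1}j_{l+1}}\otimes\dots\otimes a_ne_{i_nj_n}.$$
These maps are $\ell^1$-bounded and preserve rapid sums. So the trace and the corner embedding are mutually inverse homotopy equivalences.

Finally, $\tau$ commutes with the cyclic operators. Connes' exact sequence gives the assertion about $HC$. ∎

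## 7. K-theory of Banach algebras and complex manifolds

### 7.1. Banach algebras

**Theorem 7.1.** *For a unital Banach algebra $A$, or a filtered system of such, there is a natural fibre sequence*
$$K(\mathrm{Nuc}(A))\to K^{\rm top}(A)\xrightarrow{\rm ch}\Sigma^2HC^r(A).$$
*The first map is an isomorphism in degrees $\le0$ and an equivalence with finite coefficients.*

*Proof.* Combine (2.4) with Theorems 5.1 and 6.4, and pass to filtered colimits. The last assertion holds because $HC^r(A)$ is connective and rational. ∎

By (5.2), $\rm ch$ factors through a transformation $K^{\rm top}\to HP(S(-))$ of excisive theories. On $K_0$ this transformation is the usual Chern character.

**Corollary 7.2.** *The map $\mathrm{ch}:KU\to\bigoplus_{i\ge1}\mathbb C[2i]$ for $A=\mathbb C$ is injective on $\pi_{2i}$ for all $i\geq 1$. Consequently*
$$K_q(\mathrm{Nuc}(\mathbb C))\cong\begin{cases}\mathbb Z&q\le0\text{ even},\\ \mathbb C/\mathbb Z&q>0\text{ odd},\\0&\text{otherwise.}\end{cases}$$

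*Proof.* By Theorem 6.4, $HH(S(\mathbb C))$ is $\mathbb C$ in degree zero. So $HP_{2i}(S(\mathbb C))\cong HC_{2i-2}(S(\mathbb C))\cong\mathbb C$.

By excision, the map in question is the Chern character on $K_0(S(\Omega^{2i}\mathbb C))\cong\mathbb Z$. Here $\Omega^{2i}\mathbb C$ consists of the analytic functions on a $2i$-cube which vanish on its boundary. The cyclic cocycle $\int\mathrm{Tr}(x_0\,dx_1\cdots dx_{2i})$ evaluates on the generator to a nonzero multiple of the Chern number of the Bott class. Hence the generator has nonzero image. ∎

### 7.2. Complex manifolds

Let $M$ be a second countable complex manifold of finite dimension. Write $\mathcal O^b(U)$ for the Banach algebra of bounded holomorphic functions on $U$. Let $\mathcal K^{\rm an}$ be the sheafification of $U\mapsto K(\mathrm{Nuc}(\mathcal O^b(U)))$, and put $K^{\rm an}(M)=\Gamma(M,\mathcal K^{\rm an})$. Equivalences of sheaves of spectra on $M$ can be checked on stalks [AMN, §3.3].

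The sheaf of Clausen and Scholze comes from their descent theory for nuclear modules [Cl, CS2]. Its value on a compact Stein set $Y$ is the $K$-theory of nuclear $\mathcal O(Y)$-modules. By Proposition 2.5, the natural map from $\mathcal K^{\rm an}$ to that sheaf is an equivalence on stalks. We use their descent theory only for this identification.

**Theorem 7.3.** *There is a natural fibre sequence of sheaves*
$$\mathcal K^{\rm an}\to\underline{KU}\to\bigoplus_{i\ge1}\Omega_M^{<i}[2i],$$
*whose second map has components $\underline{KU}\xrightarrow{\mathrm{ch}_i}\underline{\mathbb C}[2i]\to\Omega^{<i}_M[2i]$. If $M$ is compact Kähler, there is an exact sequence*
$$KU^{-1}(M)\to\bigoplus_{i\geq1}\frac{H^{2i-1}(M,\mathbb C)}{F^i}\to K_0^{\rm an}(M)\to KU^0(M)\to\bigoplus_{i\geq 1}\frac{H^{2i}(M,\mathbb C)}{F^i}.$$
*In particular, a class in $KU^0(M)$ lifts to $K_0^{\rm an}(M)$ if and only if its Chern character consists of Hodge classes.*

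*Proof.* Sheafify Theorem 7.1. Shrinking polydiscs shows that $KU\to K^{\rm top}(\mathcal O_x)$ is an equivalence for every $x\in M$. So the middle sheaf is $\underline{KU}$.

For the third sheaf, take tensor products over $\mathbb C$. A bounded holomorphic function on a product of polydiscs is a rapid sum of monomials on any smaller product. Hence the stalk of $C_n^r$ at $x$ is the ring of germs on $M^{n+1}$ at $(x,\dots,x)$.

Consider the map of mixed complexes
$$f_0\otimes\dots\otimes f_n\longmapsto\frac1{n!}f_0\,df_1\cdots df_n.$$
For the continuous Hochschild complex of a polydisc it is a quasi-isomorphism, by the Koszul resolution of the diagonal [T]. It is therefore a quasi-isomorphism on our stalks. This identifies the sheafification of $\Sigma^2HC^r$ with $\bigoplus_{i\ge1}\Omega^{<i}[2i]$.

By naturality along $\mathbb C\to\mathcal O^b(U)$, the second map is obtained from that of Corollary 7.2 by including constants. A map from $KU$ to a rational spectrum is determined by its effect on homotopy groups. So its components are the $\mathrm{ch}_i$, once each summand is rescaled by a universal nonzero constant.

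Global sections commute with the direct sum, since $M$ has finite cohomological dimension and the connectivity of the summands tends to infinity. In the compact Kähler case, $H^n(M,\Omega^{<i})=H^n(M,\mathbb C)/F^i$. A rational class in $H^{2i}(M)$ lies in $F^i$ exactly when it is a Hodge class. ∎

### 7.3. Equivariant functions

We return to the formulas from which we started. Outside positive degrees, and in all degrees with finite coefficients, the analytic formula of [AMN] is itself a computation of the algebraic $K$-theory of a dualizable category.

**Corollary 7.4.** *Let a finite group $G$ act on a compact Hausdorff space $X$. There is a natural fibre sequence*
$$\Sigma HC^r(G\ltimes C(X))\to K(\mathrm{Nuc}(G\ltimes C(X)))\to\Gamma^G_{\rm Br}(X,K_G^{\rm top}).$$
*The second map is an isomorphism in degrees $\le0$ and an equivalence with finite coefficients.*

*Proof.* Apply Theorem 7.1 and the formula for $K^{\rm top}(G\ltimes C(X))$ from [AMN, §9]. ∎
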